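# Hasimoto solitons on vortex columns in a three-dimensional perfect fluid

Claude

*Autonomous unpublished manuscript*

**Abstract.** A *solitary Kelvin wave* is a localised deformation of an infinite straight vortex which travels along and rotates about its axis without change of shape. Hasimoto discovered such waves in 1972 for the binormal flow, a formal model of a thin vortex. This paper shows that each of his solitons, apart from the planar one which crosses itself, gives rise to exact solutions of the Euler equations whose vorticity lies on the boundary of an infinite tube. The result holds for capillary vortices throughout the parameter range in which long bending waves resonate with no other linear wave. It also holds for a homogeneous fluid without surface tension when the core carries a strong axial jet. The proof reduces the problem by a frequency splitting to a perturbation of the equation for Hasimoto's curve, which is nondegenerate within a class of symmetric curves.

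## 1 Introduction

### 1.1 The hydrodynamic problem

Let a perfect fluid fill $\mathbb R^3$, and let a surface $S$, diffeomorphic to a cylinder, separate a *core* $D^-$ of density $\varrho\ge0$ from an exterior $D^+$ of density one. The flow is irrotational on both sides of $S$, which has surface tension $\beta\ge0$. Two cases are of particular interest: the *hollow vortex* ($\varrho=0$) and the *homogeneous fluid* ($\varrho=1$, $\beta=0$).

We look for flows which are carried along by the screw motion with velocity field
$$V(x)=\Omega\, e_3\times x+c\,e_3 .$$
An irrotational flow of this kind satisfies $\partial_tu=-\operatorname{grad}(V\cdot u)$. Its pressure is therefore, up to a constant, the density times $V\cdot u-\frac12|u|^2$, and the Euler equations become
$$\operatorname{curl}u^\pm=0,\quad \operatorname{div}u^\pm=0\qquad\text{in }D^\pm,\tag{1}$$
$$(u^\pm-V)\cdot n=0\qquad\text{on }S,\tag{2}$$
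$$\mathcal B^+-\varrho\,\mathcal B^--\beta\mathcal H=b_0\qquad\text{on }S.\tag{3}$$
Here $\mathcal B^\pm=\frac12|u^\pm|^2-V\cdot u^\pm$, the vector $n$ is normal to $S$, and $\mathcal H$ is the sum of the principal curvatures (equal to $1$ for the unit cylinder). For the homogeneous fluid, (2) and (3) are the jump conditions which make the flow a distributional solution of the Euler equations in all of $\mathbb R^3$.

We take $b_0=\frac12-\Omega-\varrho(\frac12W^2-cW)-\beta$, so that the straight column
$$S=\{x_1^2+x_2^2=1\},\qquad u^+=\frac{e_3\times x}{x_1^2+x_2^2},\qquad u^-=We_3\tag{4}$$
with circulation $2\pi$ and jet speed $W$ solves (1)–(3). A *solitary wave* is another solution for which $S$ and $u^\pm$ approach (4) as $|x|\to\infty$. The problem is invariant under
$$S\mapsto JS,\qquad u(x)\mapsto-Ju(Jx),\qquad J=\operatorname{diag}(1,-1,-1),$$
and the waves found below have this symmetry.

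Linear waves on vortex columns go back to Kelvin [16]. Hasimoto [13] found solitons for the binormal flow, and Hopfinger & Browand [14] observed similar waves in a rotating tank. Leibovich & Ma [19] and Fukumoto & Miyazaki [8] gave formal theories which take the core into account. Whether the Euler equations themselves have such solutions is a case of the *vortex filament conjecture* (see the survey by Danesi, Merino & Vega [3]).

Rigorous constructions of thin Euler vortices following the binormal flow have relied upon axial or helical symmetry. They include the rings of Fraenkel [7], the helices of Dávila *et al.* [4] and the time-dependent rings of Guo, Jeong & Zhao [12] and García, Hassainia & Hmidi [9]. Closest to the present setting are the axisymmetric ring-shaped sheets and hollow vortices of Meyer & Seis [20]. For general closed curves there is a conditional theorem by Jerrard & Seis [15]. Soliton-type propagation on viscous filaments has been studied by Fontelos, Ispizua & Vega [6], and the conjecture for the Gross–Pitaevskii equation by del Pino *et al.* [5]. To my knowledge, Hasimoto's soliton has not previously been realised in the Euler equations.

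The obstacle peculiar to solitary waves is radiation. The wave numbers on an infinite column form a continuum, so a resonance with a linear wave cannot be removed by slightly changing a parameter. We identify two regimes without resonance and construct the solitons in both.

### 1.2 Heuristics

Linearising (1)–(3) at (4) with $V=0$, one finds a surface displacement proportional to $\mathrm e^{\mathrm i(m\theta+kx_3)}$ whenever the function
$$g(m,k)=\frac{m^2}{G_m^+(k)}+\frac{\varrho W^2k^2}{G_m^-(k)}-1-\beta(m^2+k^2-1)\tag{5}$$
vanishes. Here
$$G_m^+(k)=-\frac{|k|K_m'(|k|)}{K_m(|k|)},\qquad G_m^-(k)=\frac{|k|I_m'(|k|)}{I_m(|k|)},$$
and $I_m$, $K_m$ are the modified Bessel functions. The zeros $(\pm1,0)$ of $g$ correspond to sideways translations, and nearby
$$g(\pm1,k)=k^2\big(\varrho W^2-\log(1/|k|)+O(1)\big).$$
Accordingly, a column bent on the length scale $1/\varepsilon$ formally obeys the binormal flow
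$$\partial_tX=\mu\,X'\times X'',\qquad \mu=\tfrac12(\lambda-\varrho W^2),\qquad\lambda=\log\frac1\varepsilon,\tag{6}$$
where the prime denotes differentiation with respect to arc length (see Moore & Saffman [21] for the effect of the jet).

Hasimoto's curve with torsion $q$ is
$$\gamma^\star(s)=(a\operatorname{sech}s\cos qs,\ a\operatorname{sech}s\sin qs,\ s-a\tanh s),\qquad a=\frac2{1+q^2}.\tag{7}$$
It has unit speed and solves the equation for rigidly moving filaments (Kida [17]),
$$\gamma''=V^\star(\gamma)\times\gamma',\qquad V^\star(x)=(1+q^2)\,e_3\times x+2q\,e_3.\tag{8}$$
Under (6) the curve $\varepsilon^{-1}\gamma^\star$ therefore moves with the screw motion $V(x)=\varepsilon\mu V^\star(\varepsilon x)$, that is
$$\Omega=\varepsilon^2\mu(1+q^2),\qquad c=2\varepsilon\mu q.\tag{9}$$

For a unit tangent $\mathbf t=\gamma'\ne-e_3$, let $n_1$, $n_2$ be the images of $e_1$, $e_2$ under the smallest rotation taking $e_3$ to $\mathbf t$. In the coordinates
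$$Z=\Big(\gamma_1,\ \gamma_2,\ \frac{\mathbf t_1}{1+\mathbf t_3},\ \frac{\mathbf t_2}{1+\mathbf t_3}\Big)$$
equation (8) is a smooth system $Z'=F_0(Z)$. Since $\mathbf t^\star_3\ge1-a>-1$ for $q\neq0$, the curve (7) defines an orbit $Z^\star$ homoclinic to the origin.

**Lemma 1.1** *Suppose that $q\neq0$.*

*(i) There is $c_\star>0$ such that $|\gamma^\star(s)-\gamma^\star(s')|\ge2c_\star|s-s'|$ for all $s$, $s'$.*

*(ii) The soliton is nondegenerate: $Z\mapsto Z'-\mathrm dF_0[Z^\star]Z$ is an isomorphism from $\{Z\in H^1(0,\infty)^4: Z_2(0)=Z_3(0)=0\}$ onto $L^2(0,\infty)^4$.*

**Proof.** (i) A double point has parameters $\pm s$ with $0<s=a\tanh s$ and $qs\in\pi\mathbb Z$. This is impossible because $0<|q|s<|q|a\le1$. The inequality follows by compactness, since $\mathbf t^\star\to e_3$ at infinity and $\gamma_3^\star-s$ is bounded.

(ii) With $\zeta=\gamma_1+\mathrm i\gamma_2$, the linearisation at the origin is $\zeta''=(1+q^2)\zeta+2\mathrm iq\zeta'$, whose exponents are $\pm1+\mathrm iq$. The linearisation at $Z^\star$ thus has an exponential dichotomy on $[0,\infty)$ (Coppel [2]), so that it maps $H^1$ onto $L^2$ with a two-dimensional kernel. Translation in $s$ and rotation about $e_3$ provide two elements of the kernel. Their $(\gamma_2,\mathbf t_1)$-components at $s=0$ are $(aq,-2)$ and $(a,-aq)$, with determinant $a^2\neq0$. Exactly one element of the kernel therefore attains any given values of $Z_2(0)$, $Z_3(0)$. $\Box$

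The main result is the following.

**Theorem 1.2** *Fix $q\ne0$ and $N\in\mathbb N$, and suppose that either*

*(A) $\varrho$, $\beta$ and $W$ are fixed and satisfy $\frac13<\beta<1-2\varrho W^2$, or*

*(B) $\varrho=1$, $\beta=0$ and $2\log(1/\varepsilon)\le W^2\le\varepsilon^{-1/16}$.*

*If $\varepsilon>0$ is small enough, then (1)–(3) has a solitary-wave solution with $\Omega$, $c$ given by (9). Its surface is embedded and has the form*
$$S=\big\{\varepsilon^{-1}\gamma(\varepsilon s)+(1+\eta(\theta,s))(n_1\cos\theta+n_2\sin\theta)\big\},$$
*where $\gamma$ is a unit-speed curve and*
$$\|\gamma-\gamma^\star\|_{W^{1,\infty}}+\|\gamma''-\gamma^{\star\prime\prime}\|_{L^2}\le\frac C{\lambda+W^2},\qquad\|\eta\|_{H^{N+2}}\le C\varepsilon^{5/16}.$$
*The surface is of class $C^N$, and $u^\pm$ are bounded and of class $C^N$ up to it. In case (B) neither $C$ nor the threshold for $\varepsilon$ depends upon $W$.*

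**Corollary 1.3** *For every sufficiently large $W$, the column (4) carries solitary waves which solve the homogeneous incompressible Euler equations in $\mathbb R^3\times\mathbb R$. There is one for each $\varepsilon\in[\mathrm e^{-W^2/2},W^{-32}]$.*

**Remark 1.4**

(i) After lengths are multiplied by $\varepsilon$, the core has radius about $\varepsilon$ and stays within $O(1/\lambda)$ of Hasimoto's solution for all time. In case (A), which includes hollow vortices with $\frac13<\beta<1$, the coefficient $\mu\sim\frac12\log(1/\varepsilon)$ is the classical one. In case (B) the jet reverses its sign.

(ii) Condition (A) describes exactly those fixed columns for which $g$ has no zeros other than $(\pm1,0)$ (Remark A.2). We do not prove nonexistence for the others.

(iii) The theorem concerns vortex sheets. It makes no assertion about smooth vorticity, uniqueness or stability.

### 1.3 Reformulation

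The waves are displaced by about $1/\varepsilon$ core radii and form a loop when $|q|<1$, so $S$ is not a graph over the straight cylinder. We describe it by a curve and a cross-section, and label the curve by its defect $f=(f_1,f_2)$ in equation (8):
$$\gamma''=V^\star(\gamma)\times\gamma'+f_1n_1+f_2n_2,\qquad\text{that is}\qquad Z'=F_0(Z)+F_1(Z)f.\tag{10}$$
By Lemma 1.1, every small symmetric $f$ determines a curve $\gamma$ near $\gamma^\star$.

Put $X(s)=\varepsilon^{-1}\gamma(\varepsilon s)$, and from now on regard $\mathbf t$, $n_1$, $n_2$ as functions of the arc length $s$ of $X$. Write
$$y=re,\qquad e=(\cos\theta,\sin\theta),\qquad Y=y_1n_1+y_2n_2,\qquad e_r=Y/r,\qquad e_\theta=\mathbf t\times e_r.$$
For a function $\eta$ on the cylinder $\Sigma=\{r=1\}$ in $(y,s)$-space define
$$\Psi_\eta(y,s)=X(s)+(1+E\eta)Y,$$
where $E\eta$ is an extension of $\eta$ supported in $\frac12\le r\le\frac32$. In Section 2 we solve (1), (2) for $S=\Psi_\eta(\Sigma)$. What remains is the scalar equation
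$$\mathcal J(f,\eta):=(\mathcal B^+-\varrho\,\mathcal B^--\beta\mathcal H-b_0)\circ\Psi_\eta=0\qquad\text{on }\Sigma.\tag{11}$$

### 1.4 Reduction

The strategy comes from the construction of three-dimensional solitary water waves by Groves & Wahlén [11], which builds on Groves [10] and Buffoni, Groves & Wahlén [1]. One cuts out the frequencies near the zeros of the dispersion relation and solves for all the others. The remaining equation perturbs a model equation with a nondegenerate symmetric solution. Here (8) plays the part which the KP-I equation has in [11].

Let $\chi$ be the indicator function of the set
$$\{(m,k):|m|=1,\ |k|\le\delta\},\qquad\delta=\varepsilon^{1/16}.$$
These frequencies are assigned to the curve and the others to $\eta$. Section 3 solves $(1-\chi(D))\mathcal J(f,\eta)=0$ for $\eta=\eta(f)$. Section 4 shows that $\chi(D)\mathcal J(f,\eta(f))=0$ takes the form
$$(\mathcal L-\varrho W^2)f^\varepsilon+\text{remainder}=0,\qquad f^\varepsilon(s)=\varepsilon f(\varepsilon s),$$
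in which
$$\mathcal Lw(s)=\frac12\int_{1<|\sigma|<1/\varepsilon}\frac{w(s+\sigma)}{|\sigma|}\,\mathrm d\sigma$$
retains the logarithmic dispersion of bending waves. The formal limit of this equation is $f=0$, which is (8). We solve it in Section 5 by a fixed-point argument in the weak topology.

### 1.5 Function spaces

Fix $j=N+2$ and put $\Lambda=\lambda+W^2$. In both cases
$$|\mu|\lesssim\Lambda\lesssim\delta^{-1}.$$
Constants implied by $\lesssim$ do not depend upon $\varepsilon$, $f$, $\eta$ or, in case (B), $W$. For a function $w$ on $\mathbb R$, on $\Sigma$ or on one of the sets
$$K^-=\{r<1\},\qquad K^+=\{1<r<2\},$$
the notation $w=\mathcal O(h)$ means that $\|w\|_{H^n}\lesssim h$ for each fixed $n$, and $w=\mathcal O_0(h)$ means that $\|w\|_{L^2}\lesssim h$. The symbol $\nabla$ is the gradient in $(y,s)$, while $\operatorname{grad}$ is the gradient in $x$.

Let $\mathcal Y=H^{j-1/2}(\Sigma)$. Let $\mathcal X=H^{j+3/2}(\Sigma)$ in case (A) and $\mathcal X=H^{j+1/2}(\Sigma)$ in case (B). These spaces are restricted to functions invariant under $(\theta,s)\mapsto(-\theta,-s)$. The linear operator $E$ is chosen to commute with this reflection and to be bounded from $\mathcal X$ to $H^{j+1}(\mathbb R^3)$.

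**Proposition 1.5** *There are $R_1>0$ and a closed ball about $Z^\star$ in $H^1(\mathbb R)^4$ with the following property. If $f_1$ is even, $f_2$ is odd and $\|f\|_{L^2}\le R_1$, then (10) has exactly one solution with $Z$ in this ball and $\gamma(-s)=J\gamma(s)$. It satisfies*
$$\|Z-Z^\star\|_{H^1}+\|\gamma-\gamma^\star\|_{W^{1,\infty}}\lesssim\|f\|_{L^2},\qquad|\gamma(s)-\gamma(s')|\ge c_\star|s-s'|.\tag{12}$$

**Proof.** Lemma 1.1(ii) and the implicit-function theorem solve (10) on $(0,\infty)$ with $Z_2(0)=Z_3(0)=0$. Set $\gamma_3(s)=\int_0^s\mathbf t_3$. The solution extends by reflection because
$$V^\star(Jx)=-JV^\star(x),\qquad n_1(-J\mathbf t)=Jn_1(\mathbf t),\qquad n_2(-J\mathbf t)=-Jn_2(\mathbf t).$$
Since $1-\mathbf t_3$ vanishes to second order at $Z=0$, we have $\|\mathbf t_3-\mathbf t_3^\star\|_{L^1}\lesssim\|f\|_{L^2}$, which completes the first estimate. The second holds as soon as $\|\mathbf t-\mathbf t^\star\|_\infty\le c_\star$. $\Box$

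We take $f$ from the set
$$X_1=\{f\in L^2(\mathbb R)^2:\ f_1\text{ even},\ f_2\text{ odd},\ \operatorname{supp}\hat f\subseteq[-\delta/\varepsilon,\delta/\varepsilon],\ \|f\|_{L^2}\le R_1\}.$$
Write $Z^\varepsilon(s)=Z(\varepsilon s)$, and define $\kappa=(\kappa_1,\kappa_2)$, $\tau$ and $v=(v_1,v_2)$ by
$$\mathbf t'=\kappa_1n_1+\kappa_2n_2,\qquad\tau=n_1'\cdot n_2,\qquad v_i=(V^\star(\varepsilon X)\times\mathbf t)\cdot n_i.$$
Then $v$ is a smooth function of $Z^\varepsilon$ which vanishes at the origin, and
$$\kappa=\varepsilon v+f^\varepsilon,\qquad\partial_s\Psi_0=(1-\kappa\cdot y)\mathbf t+\tau\,\mathbf t\times Y,\qquad\partial_\theta\Psi_0=\mathbf t\times Y.\tag{13}$$
We also use the matrix
$$A_\eta=\det(\mathrm d\Psi_\eta)\,(\mathrm d\Psi_\eta^T\mathrm d\Psi_\eta)^{-1}.$$

**Proposition 1.6** *Suppose that $f\in X_1$.*

*(i) The functions $(Z^\varepsilon)'$, $\kappa$ and $\tau$ are $\mathcal O(\varepsilon^{1/2})$, as is $\varepsilon F(Z^\varepsilon)$ for each smooth $F$ with $F(0)=0$. Moreover $\kappa'=\mathcal O(\delta\varepsilon^{1/2})$.*

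*(ii) The map $\Psi_0$ embeds $\{r\le2\varepsilon^{-1/4}\}$ in $\mathbb R^3$, and $|A_0-I|\lesssim\varepsilon^{1/2}r$ there.*

**Proof.** (i) We have $\varepsilon Z^\varepsilon=\mathcal O_0(\varepsilon^{1/2})$, and the support condition gives $f^\varepsilon=\mathcal O(\varepsilon^{1/2})$ and $(f^\varepsilon)'=\mathcal O(\delta\varepsilon^{1/2})$. Differentiating $(Z^\varepsilon)'=\varepsilon F_0(Z^\varepsilon)+F_1(Z^\varepsilon)f^\varepsilon$ repeatedly proves the estimate for $(Z^\varepsilon)'$ by induction. The others follow from it and (13).

(ii) The bound for $A_0$ and the local invertibility of $\Psi_0$ follow from (13). Suppose that $x=\Psi_0(y,s)=\Psi_0(y',s')$. Then $|s-s'|\lesssim\varepsilon^{-1/4}$ by (12). The function $(x-X)\cdot\mathbf t$ vanishes at $s$ and $s'$ and has derivative $-1+O(\varepsilon^{1/4})$ between them. Hence $s=s'$ and $y=y'$. $\Box$

## 2 Analyticity

### 2.1 The boundary-value problems

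Let $D_0^\pm$ be the two sides of the *unit tube* $\Psi_0(\Sigma)$. Given a vector field $Q\in L^2(K^\pm)$, the Riesz theorem provides a unique gradient $\operatorname{grad}\phi\in L^2(D_0^\pm)$ such that
$$\int_{D_0^\pm}\operatorname{grad}\phi\cdot\operatorname{grad}\psi\,\mathrm dx=\int_{K^\pm}Q\cdot\nabla\psi\,\mathrm dy\,\mathrm ds\tag{14}$$
for all $\psi$ with square-integrable gradient. Functions near the tube are identified with their compositions with $\Psi_0$. We set $P^\pm Q=\nabla\phi|_{K^\pm}$. A superscript $\flat$ marks the corresponding objects for the straight column, where $\Psi_0$ is the identity.

It suffices to check (14) for $\psi\in C_c^\infty(\mathbb R^3)$, since their gradients are dense. To see this, let $\bar\psi(s)$ be the mean of $\psi$ over a cross-section of $K^\pm$, so that $\psi-\bar\psi\in H^1(K^\pm)$ by Poincaré's inequality. For $D_0^-$ it remains to approximate $\bar\psi'$ in $L^2(\mathbb R)$ by derivatives of test functions. For $D_0^+$, extend $\psi$ into the tube as $\bar\psi$ plus a cut-off reflection of $\psi-\bar\psi$, and use the density statement for $\mathbb R^3$.

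**Lemma 2.1** *For each $n\in\mathbb N$, and for $Q\in H^n(K^\pm)$ vanishing in $r>\frac32$,*
$$\|P^{\pm\flat}Q\|_{H^n}\lesssim\|Q\|_{H^n},\qquad\|(P^\pm-P^{\pm\flat})Q\|_{H^n}\lesssim\varepsilon^{1/4}\|Q\|_{H^n}.$$

**Proof.** Apply the local regularity estimates for the Neumann problem on pieces of the tube of unit length, and sum their squares. Together with the energy estimate this gives the first inequality, even with $\{1<r<4\}$ in place of $K^+$ on the left.

Near the tube, $\phi-\phi^\flat$ solves the Neumann problem with coefficients $A_0$ and datum $(I-A_0)\nabla\phi^\flat$. By the same local estimates it is enough to prove that
$$\|\nabla(\phi-\phi^\flat)\|_{L^2(r<4)}\lesssim\varepsilon^{1/4}\|Q\|_{L^2}.\tag{15}$$
In the core this follows by testing with $\phi-\phi^\flat$. In the exterior we must first localise $\phi^\flat$.

Take the Fourier transform in $(\theta,s)$, fix $(m,k)$ with $k\ne0$, and write $\|\hat Q\|$ for the norm in $L^2((1,2),r\,\mathrm dr)$. The energy estimate holds for each mode, and $\hat\phi^\flat$ is a multiple of $K_m(|k|r)$ for $r\ge2$. We claim that for $r>2$
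$$|\hat\phi^\flat(r)|\lesssim r^{-1}\|\hat Q\|,\qquad\text{and}\qquad|\partial_r\hat\phi^\flat(r)|\lesssim|k|r^{-1}\|\hat Q\|\quad\text{if }m=0.\tag{16}$$

If $m\ne0$, the energy controls $|\hat\phi^\flat(2)|$, and $rK_m(|k|r)$ decreases. If $m=0$, we use the field $\Pi=\nabla\phi^\flat-Q$, which is divergence free and tangent to $\Sigma$. Integrating its divergence gives
$$2\,\partial_r\hat\phi^\flat(2+)=-\mathrm ik\int_1^2\hat\Pi_s\,r\,\mathrm dr.$$
The second bound in (16) follows because $rK_1(|k|r)$ decreases. It implies the first because $K_0\le K_1$.

Put $R=\varepsilon^{-1/4}$. By (16) and Caccioppoli's inequality,
$$R^{-1}\|\phi^\flat\|_{L^2(R/2<r<2R)}+\|\nabla\phi^\flat\|_{L^2(r>R)}\lesssim R^{-1}\|Q\|_{L^2}.$$
Choose a cut-off $\zeta_R(r)$ equal to $1$ for $r\le R$ and $0$ for $r\ge2R$, with $|\zeta_R'|\lesssim R^{-1}$. Let $\Xi$ be the field whose only nonzero cylindrical components are
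$$\hat\Xi_\theta=-\frac{r\zeta_R'\,\partial_r\hat\phi^\flat}{\mathrm im}\quad(m\ne0),\qquad\hat\Xi_s=-\frac{\zeta_R'\,\partial_r\hat\phi^\flat}{\mathrm ik}\quad(m=0).$$
Then $\Pi_R=\zeta_R\Pi+\Xi$ is divergence free and tangent to $\Sigma$. The preceding estimates give $\|\Xi\|_{L^2}\lesssim R^{-1}\|Q\|_{L^2}$, and hence
$$\|\nabla(\zeta_R\phi^\flat)-\Pi_R-Q\|_{L^2}\lesssim R^{-1}\|Q\|_{L^2}.$$

These fields are supported in $r\le2R$, where $\Psi_0$ is an embedding and $|A_0-I|\lesssim\varepsilon^{1/4}$. Thus $\zeta_R\phi^\flat$, regarded as a function on $D_0^+$, satisfies (14) with an error bounded by $C\varepsilon^{1/4}\|Q\|_{L^2}\|\operatorname{grad}\psi\|_{L^2}$. Taking $\psi=\phi-\zeta_R\phi^\flat$ proves (15). $\Box$

### 2.2 The flow around the unit tube

The Biot–Savart field
$$B(x)=\frac12\int_{\mathbb R}\frac{\mathbf t(s')\times(x-X(s'))}{|x-X(s')|^3}\,\mathrm ds'$$
is well defined by (12), and is irrotational and solenoidal away from the curve. Let $M$ be the Hardy–Littlewood maximal function of $|\kappa|+\varepsilon|\mathbf t-e_3|$. By Proposition 1.6 it is bounded and $M=\mathcal O_0(\varepsilon^{1/2})$.

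**Lemma 2.2** *At $x=\Psi_0(y,s)$ one has $|B\cdot\mathbf t|\lesssim M(s)$ for $0<r\le4$, and*
$$\Big|B-\frac{e_\theta}r-U\Big|\lesssim M(s)\quad\text{for }\tfrac12\le r\le4,\qquad U=\frac12\,\mathbf t\times\sum_{i=1}^2(\mathcal L\kappa_i)n_i.$$
*Furthermore $B-e_\theta/r=\mathcal O(\lambda\varepsilon^{1/2})$ on $K^+$.*

**Proof.** Fix $s$, write $\mathbf t=\mathbf t(s)$ and $M=M(s)$, and set
$$\alpha(\sigma)=\mathbf t(s+\sigma)-\mathbf t,\qquad d(\sigma)=\int_0^\sigma\alpha,\qquad\rho=(r^2+\sigma^2)^{1/2},\qquad\Delta=|x-X(s+\sigma)|.$$
Then $x-X(s+\sigma)=Y-\sigma\mathbf t-d$ and
$$|\alpha|+|d|/|\sigma|\lesssim\min\big(|\sigma|M,(\varepsilon|\sigma|)^{1/2}\big).$$
We have $\Delta\gtrsim\rho$, by this estimate for bounded $\sigma$ and by (12) for large $\sigma$. Hence $|\Delta^{-3}-\rho^{-3}|\lesssim|d|\rho^{-4}$. The numerator of the integrand is
$$(\mathbf t+\alpha)\times Y+\big[\mathbf t\times(\sigma\alpha-d)-\alpha\times d\big].$$

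Since $\int\rho^{-3}\mathrm d\sigma=2r^{-2}$ and $\int r|\sigma|\rho^{-3}\mathrm d\sigma=2$, the first term contributes $e_\theta/r+O(M)$.

The bracket equals $-\int_0^\sigma\mathbf t(s+\sigma)\times\mathbf t(s+\sigma')\,\mathrm d\sigma'$, so it is bounded by
$$C|\sigma|\big(|\mathbf t(s+\sigma)-e_3|+M/\varepsilon\big).$$
Its contribution from $|\sigma|>1/\varepsilon$ is therefore $O(M)$. Here and below we use the fact that convolution with an even kernel which decreases in $|\sigma|$ is bounded by the integral of the kernel times the maximal function.

For $|\sigma|<1/\varepsilon$ we have $|\alpha\times d|\Delta^{-3}\lesssim M\varepsilon^{1/2}|\sigma|^{-1/2}$, which integrates to $O(M)$. The remaining term is perpendicular to $\mathbf t$, and this proves the first assertion.

Now suppose that $r\ge\frac12$, and note that
$$\sigma\alpha-d=\int_0^\sigma\sigma'\,\mathbf t'(s+\sigma')\,\mathrm d\sigma'=O(\sigma^2M).$$
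With errors $O(M)$ we may discard $|\sigma|<1$ and replace $\Delta^{-3}$ by $|\sigma|^{-3}$ elsewhere, the relative error being $O((\varepsilon|\sigma|)^{1/2}+\sigma^{-2})$. Fubini's theorem gives
$$\int_{1<|\sigma|<1/\varepsilon}\frac{\sigma\alpha-d}{|\sigma|^3}\,\mathrm d\sigma=\frac12\int_{|\sigma|<1/\varepsilon}|\sigma|\,\mathbf t'(s+\sigma)\big(\max(1,|\sigma|)^{-2}-\varepsilon^2\big)\mathrm d\sigma=\mathcal L\mathbf t'+O(M).$$
Because $|n_i(s+\sigma)-n_i(s)|\lesssim(\varepsilon|\sigma|)^{1/2}$, we have $\mathcal L\mathbf t'=\sum(\mathcal L\kappa_i)n_i+O(M)$. This proves the second assertion.

The operator $\mathcal L$ has norm at most $\lambda$, so $B-e_\theta/r=\mathcal O_0(\lambda\varepsilon^{1/2})$ on $\{\frac12<r<4\}$. By (13), the field $e_\theta/r$ corresponds to the closed form $\mathrm d\theta+\tau\,\mathrm ds$, and its divergence is $\mathcal O(\varepsilon^{1/2})$. Interior estimates for the div–curl system give the last assertion. $\Box$

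For a vector field $u$ we write $\tilde u=\mathrm d\Psi_\eta^T(u\circ\Psi_\eta)$ for its pull-back. In the next two lemmas $\eta=0$.

**Lemma 2.3** *Equations (1), (2) have a solution $u_0^+=B+\operatorname{grad}\phi$ in $D_0^+$ with $\operatorname{grad}\phi\in L^2$ and $\tilde u_0^+=\nabla\theta+\mathcal O(\Lambda\varepsilon^{1/2})$ on $K^+$. On $\Sigma$ the function $\mathcal B^+-\frac12+\Omega$ is $\mathcal O(\Lambda\varepsilon^{1/2})$ and equals*
$$(\mathcal L\kappa-2\varepsilon\mu v)\cdot e+\mathcal O_0(\varepsilon^{1/2}).$$

**Proof.** Let $w=(w_1,w_2)$ be the components of $U-V(X)$ along $n_1$, $n_2$. Proposition 1.6 and $\Lambda\delta\lesssim1$ give $w=\mathcal O(\Lambda\varepsilon^{1/2})$ and $w'=\mathcal O(\varepsilon^{1/2})$.

On the unit tube $V=V(X)+\Omega e_3\times e_r$. The flux of $B-V$ through it, per unit $\mathrm d\theta\,\mathrm ds$, is therefore
$$b=(1-\kappa\cdot e)(B-V(X))\cdot e_r.$$
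By Lemma 2.2, $b=\mathcal O(\Lambda\varepsilon^{1/2})$ and $b=w\cdot e+\mathcal O_0(\varepsilon^{1/2})$.

Let $\Phi(s)$ be the flux of $B-V$ through the cross-section of the tube at $s$. Since $B-V$ is divergence free in the sense of distributions, $\int b\,\mathrm d\theta=-\Phi'$. The flux of $V$ is $\pi V(X)\cdot\mathbf t=\pi c+\mathcal O(\Lambda\varepsilon^{1/2})$, and that of $B$ is $O(M)$. Hence $b_2=-(\Phi+\pi c)/2\pi$ is $\mathcal O(\Lambda\varepsilon^{1/2})$. Integrating the mean-free part of $b$ in $\theta$, we obtain
$$b=\partial_\theta b_1+\partial_sb_2,\qquad b_1,b_2=\mathcal O(\Lambda\varepsilon^{1/2}).$$

Choose $\zeta(r)$ with $\zeta(1)=1$ and $\zeta=0$ for $r\ge\frac32$. The vector field
$$Q=r^{-1}\big(-\zeta b\,\partial_r+\zeta'b_1\,\partial_\theta+\zeta'b_2\,\partial_s\big)$$
is divergence free, so that $\int_{K^+}Q\cdot\nabla\psi=\int_\Sigma b\psi$. With $\phi$ given by (14), the field $u_0^+$ thus solves (1), (2), and Lemmas 2.1 and 2.2 give the estimate for $\tilde u^+_0$.

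For the straight column $\hat\phi^\flat=\hat b/G_m^+$ on $\Sigma$. By (21) below, $|m|/G_m^+\le1$ and $|1/G_{\pm1}^+-1|\le|k|$. Lemma 2.1 and the bound for $w'$ now show that
$$\partial_\theta\phi=\partial_\theta(w\cdot e)+\mathcal O_0(\varepsilon^{1/2})=(U-V(X))\cdot e_\theta+\mathcal O_0(\varepsilon^{1/2})\qquad\text{on }\Sigma.$$
Finally, $V\cdot e_\theta=V(X)\cdot e_\theta+\Omega\mathbf t_3$, so that
$$\mathcal B^+-\tfrac12+\Omega=(u_0^+-e_\theta-V(X))\cdot e_\theta+\mathcal O(\Lambda^2\varepsilon)=2(U-V(X))\cdot e_\theta+\mathcal O_0(\varepsilon^{1/2}).$$
The middle expression is $\mathcal O(\Lambda\varepsilon^{1/2})$. In the last one, $2U\cdot e_\theta=\mathcal L\kappa\cdot e$ and $V(X)\cdot e_\theta=\varepsilon\mu\,v\cdot e$. $\Box$

**Lemma 2.4** *Equations (1), (2) have a solution $u_0^-$ in $D_0^-$ with $\tilde u_0^-=W\nabla s+\mathcal O(\Lambda\varepsilon^{1/2})$ and*
$$\mathcal B^-=\tfrac12W^2-cW+W^2\kappa\cdot e+\mathcal O(\varepsilon^{1/2})\qquad\text{on }\Sigma.$$

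**Proof.** Note that $\operatorname{grad}s=\mathbf t/(1-\kappa\cdot y)$, and consider
$$u^\sharp=\operatorname{grad}\Big((W-c)s+\int_0^sV(X)\cdot\mathbf t+V(X)\cdot Y\Big)=\big(W-c+\Omega(e_3\times\mathbf t)\cdot Y\big)\operatorname{grad}s+V(X).$$
Since $\Omega(\mathbf t-e_3)=\mathcal O(\Lambda\varepsilon^{3/2})$, we have
$$u^\sharp-V=(W-c)\operatorname{grad}s-\Omega\,\mathbf t\times Y+\mathcal O(\varepsilon).$$
By (13), its flux density $A_0(\tilde u^\sharp-\tilde V)$ equals
$$\big[(W-c)(\partial_s-\tau\partial_\theta)-\Omega\partial_\theta\big]+(W-c)(\kappa\cdot y)\partial_s+\mathcal O(\Lambda^{1/2}\varepsilon).$$
The field in square brackets is divergence free and tangent to $\Sigma$. For the next term, two integrations by parts give
$$\int_{K^-}(\kappa\cdot y)\,\partial_s\psi=-\frac12\int_{K^-}(1-r^2)\,\kappa'\cdot\nabla_y\psi.$$
The flux density therefore acts on gradients of test functions in the same way as a field $Q=\mathcal O(\Lambda^{1/2}\delta\varepsilon^{1/2})$. Hence $\tilde u_0^-=\tilde u^\sharp-P^-Q$ defines a solution of (1), (2), and it satisfies the first estimate.

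Because $\Lambda\delta\lesssim1$, we find on $\Sigma$ that
$$\tfrac12|u_0^--V|^2=\tfrac12(W-c)^2+\tfrac12\Omega^2+W^2\kappa\cdot e+\mathcal O(\varepsilon^{1/2}).$$
Subtracting $\frac12|V|^2=\frac12(c^2+\Omega^2)+\mathcal O(\Lambda^2\varepsilon^{3/2})$ gives the formula for $\mathcal B^-$. $\Box$

The unit tube has $\mathcal H=1-\kappa\cdot e/(1-\kappa\cdot e)=1+\mathcal O(\varepsilon^{1/2})$, so the two lemmas combine as follows.

**Corollary 2.5** *One has $\mathcal J(f,0)=\mathcal O(\Lambda\varepsilon^{1/2})$ and*
$$\mathcal J(f,0)=\big((\mathcal L-\varrho W^2)\kappa-2\varepsilon\mu v\big)\cdot e+\mathcal O_0(\varepsilon^{1/2}).$$

### 2.3 Taylor expansions

For small $\eta$, the map $\Psi_\eta\circ\Psi_0^{-1}$ extends by the identity to a diffeomorphism of $\mathbb R^3$. We obtain $u^\pm$ by transporting $u_0^\pm+\operatorname{grad}\phi^\pm$ with this map as a closed one-form. Thus $u^\pm$ is irrotational, and $\tilde u^\pm=\tilde u_0^\pm+z^\pm$ with $z^\pm=\nabla\phi^\pm$ on $K^\pm$.

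The rest of (1), (2) states that $u^\pm-V$ is orthogonal in $D^\pm$ to gradients of test functions. Subtracting the same statement for $\eta=0$, we see that it holds if
$$z^\pm=-P^\pm\big[(A_\eta-A_0)(\tilde u_0^\pm+z^\pm)-(A_\eta\tilde V_\eta-A_0\tilde V_0)\big],\tag{17}$$
where $\tilde V_\eta$ is the pull-back of $V$ by $\Psi_\eta$ and $\phi^\pm$ is the corresponding potential from (14).

Let $\mathcal J^\flat(\eta)$ be the result of the same construction for the straight column with $V=0$, so that $\mathcal J^\flat(0)=0$.

**Theorem 2.6** *There is $R_2>0$, independent of $\varepsilon$ and $f\in X_1$, such that (17) has a unique solution $z^\pm\in H^j(K^\pm)$ for $\|\eta\|_{\mathcal X}<R_2$. The maps $\mathcal J(f,\cdot)$ and $\mathcal J^\flat$ take values in $\mathcal Y$ and extend holomorphically to the complex ball of radius $R_2$, where*
$$\|\mathcal J^\flat(\eta)\|_{\mathcal Y}\lesssim\Lambda,\qquad\|\mathcal J(f,\eta)-\mathcal J(f,0)-\mathcal J^\flat(\eta)\|_{\mathcal Y}\lesssim\Lambda\varepsilon^{1/4}.$$

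**Proof.** The space $W^{j,\infty}(K^\pm)+H^j(K^\pm)$ is a Banach algebra in which $H^j(K^\pm)$ is an ideal. In the frame $(n_1,n_2,\mathbf t)$, the matrix $\mathrm d\Psi_\eta$ is close to the identity, and its entries are polynomials in $y$, $E\eta$, $\nabla E\eta$, $\kappa$ and $\tau$.

It follows that $A_\eta-A_0$ is a holomorphic $H^j$-valued function on a fixed ball, with norm $O(\|\eta\|_{\mathcal X})$. It differs from $A_\eta^\flat-I$ by $O(\varepsilon^{1/2})$ in $H^j$. The same statements hold for the inverse metric $(\mathrm d\Psi_\eta^T\mathrm d\Psi_\eta)^{-1}$. Since $V$ is affine, $\tilde V_\eta$ is a polynomial in $\eta$, and
$$\|\tilde V_0\|_{W^{j,\infty}}+\|\tilde V_\eta-\tilde V_0\|_{H^j}\lesssim\Lambda\varepsilon.$$

If $R_2$ is small, Lemma 2.1 shows that $z\mapsto P^\pm[(A_\eta-A_0)z]$ has norm at most $\frac12$. A Neumann series then solves (17) holomorphically, with $\|z^+\|_{H^j}\lesssim1$ and $\|z^-\|_{H^j}\lesssim\Lambda^{1/2}$. Subtracting the equation for the straight column and using Lemmas 2.1, 2.3 and 2.4, we obtain
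$$\|z^+-z^{+\flat}\|_{H^j}\lesssim\varepsilon^{1/4},\qquad\|z^--z^{-\flat}\|_{H^j}\lesssim\Lambda^{1/2}\varepsilon^{1/4}.$$

The function $\mathcal B^\pm$ is a quadratic expression in $\tilde u^\pm$ and $\tilde V_\eta$ whose coefficients are given by the inverse metric. Each term in its increment from $\eta=0$ contains $z^\pm$, $\tilde V_\eta-\tilde V_0$ or the increment of the inverse metric. The increment thus lies in $H^j$, and taking traces gives the stated bounds for this part of $\mathcal J$.

The curvature $\mathcal H$ occurs only in case (A). It is an analytic function of $\theta$, $\kappa$, $\tau$, $\kappa'$, $\tau'$ and the derivatives of $\eta$ up to second order. Its increment therefore lies in the algebra $H^{j-1/2}(\Sigma)$ and differs from that for the straight column by $O(\varepsilon^{1/2})$.

Each step of the construction respects the symmetry $J$, so the values of $\mathcal J$ are invariant under $(\theta,s)\mapsto(-\theta,-s)$. $\Box$

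**Corollary 2.7** *One can write*
$$\mathcal J(f,\eta)=\mathcal J(f,0)+g(D)\eta+\mathcal R(f,\eta),$$
*where $\mathcal R(f,0)=0$ and*
$$\|\mathrm d_2\mathcal R[f,\eta]\|_{L(\mathcal X,\mathcal Y)}\lesssim\Lambda(\varepsilon^{1/4}+\|\eta\|_{\mathcal X})\qquad\text{for }\|\eta\|_{\mathcal X}\le\tfrac12R_2.$$

**Proof.** For the straight column, the linearised potentials $\varphi^\pm$ are harmonic and satisfy $\partial_r\varphi^+=\eta_\theta$ and $\partial_r\varphi^-=W\eta_s$ on $\Sigma$. Their traces are therefore given by
$$\hat\varphi^+=-\mathrm im\hat\eta/G_m^+,\qquad\hat\varphi^-=\mathrm iWk\hat\eta/G_m^-.$$
The linearisations of $\mathcal B^+$, $\mathcal B^-$ and $\mathcal H$ are $\varphi^+_\theta-\eta$, $W\varphi_s^-$ and $-\eta-\eta_{\theta\theta}-\eta_{ss}$. Hence $\mathrm d\mathcal J^\flat[0]=g(D)$, and the estimate follows from Theorem 2.6 and Cauchy's inequalities. $\Box$

## 3 The reduction procedure

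By Lemma A.1, the operator $(1-\chi(D))g(D)^{-1}$ maps $\mathcal Y$ to $\mathcal X$ with norm $O(\delta^{-2})$. For $\eta$ in the set
$$X_2=\{\eta\in(1-\chi(D))\mathcal X:\|\eta\|_{\mathcal X}\le\varepsilon^{1/4}\},$$
the equation $(1-\chi(D))\mathcal J(f,\eta)=0$ is thus equivalent to
$$\eta=-(1-\chi(D))g(D)^{-1}\big(\mathcal J(f,0)+\mathcal R(f,\eta)\big).\tag{18}$$

**Theorem 3.1** *For each $f\in X_1$, equation (18) has exactly one solution $\eta(f)\in X_2$, and*
$$\|\eta(f)\|_{\mathcal X}\lesssim\varepsilon^{5/16},\qquad\|\mathcal R(f,\eta(f))\|_{\mathcal Y}\lesssim\varepsilon^{1/2}.$$

**Proof.** Recall that $\Lambda\lesssim\delta^{-1}=\varepsilon^{-1/16}$. By Corollary 2.7, the right-hand side of (18) has Lipschitz constant $O(\delta^{-3}\varepsilon^{1/4})=O(\varepsilon^{1/16})$ on $X_2$. By Corollary 2.5, its value at $\eta=0$ has norm $O(\delta^{-3}\varepsilon^{1/2})=O(\varepsilon^{5/16})$.

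For small $\varepsilon$ it is therefore a contraction of $X_2$, and its fixed point obeys the first estimate. The second follows because $\Lambda\varepsilon^{1/4}\varepsilon^{5/16}\lesssim\varepsilon^{1/2}$. $\Box$

## 4 Derivation of the reduced equation

It remains to solve $\chi(D)\mathcal J(f,\eta(f))=0$. The operator $\mathcal L$ has the symbol
$$\ell(k)=\int_1^{1/\varepsilon}\frac{\cos k\sigma}\sigma\,\mathrm d\sigma.$$

**Proposition 4.1** *One has $|\ell(k)-\lambda|\le|k|/\varepsilon$ for all $k$, and $|\ell(k)-\varrho W^2|\gtrsim\Lambda$ for $|k|\le\delta$.*

**Proof.** The first inequality follows from $|1-\cos x|\le|x|$.

In case (B) the second holds because $\ell\le\lambda\le\frac12W^2$.

In case (A), the first inequality gives $\ell(k)\ge\lambda-1$ for $|k|\le\varepsilon$. For $\varepsilon<|k|\le\delta$, splitting the integral at $\sigma=1/|k|$ gives $\ell(k)=\log(1/|k|)+O(1)$. Hence $\ell(k)\ge\frac1{16}\lambda-C$ for $|k|\le\delta$, while $\varrho W^2$ is fixed. $\Box$

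**Lemma 4.2** *For $f\in X_1$,*
$$\chi(D)\mathcal J(f,\eta(f))=\big((\mathcal L-\varrho W^2)f^\varepsilon+\mathcal E(f)\big)\cdot e,\qquad\|\mathcal E(f)\|_{L^2}\lesssim\varepsilon^{1/2}.\tag{19}$$
*The Fourier transform of $\mathcal E(f)$ is supported in $[-\delta,\delta]$. Its first component is even and its second is odd.*

**Proof.** Every function in $\chi(D)\mathcal Y$ has the form $w(s)\cdot e$, where $w$ has the stated support and parity. These properties are shared by $(\mathcal L-\varrho W^2)f^\varepsilon$, so only the estimate needs proof.

Equations (6) and (13) give
$$(\mathcal L-\varrho W^2)\kappa-2\varepsilon\mu v=(\mathcal L-\varrho W^2)f^\varepsilon+\varepsilon(\mathcal L-\lambda)v.$$
By Propositions 4.1 and 1.6,
$$\|\varepsilon(\mathcal L-\lambda)v\|_{L^2}\le\|v'\|_{L^2}\lesssim\varepsilon^{1/2}.$$
Since $\chi(D)g(D)\eta(f)=0$, the result follows from Corollaries 2.5 and 2.7 and Theorem 3.1. $\Box$

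## 5 Solution of the reduced equation

Define $\mathcal T(f)$ by
$$(\mathcal T(f))^\varepsilon=-(\mathcal L-\varrho W^2)^{-1}\mathcal E(f),$$
so that the reduced equation reads $f=\mathcal T(f)$. Since $\|f^\varepsilon\|_{L^2}=\varepsilon^{1/2}\|f\|_{L^2}$, Proposition 4.1 and Lemma 4.2 show that
$$\|\mathcal T(f)\|_{L^2}\lesssim\Lambda^{-1}.\tag{20}$$
Thus $\mathcal T$ maps $X_1$ into itself when $\varepsilon$ is small. We fix such an $\varepsilon$ and use the Schauder–Tychonoff theorem in the following form.

**Theorem 5.1** *A weakly sequentially continuous map of a nonempty closed bounded convex subset of a separable Hilbert space into itself has a fixed point.*

**Lemma 5.2** *If $f_n\rightharpoonup f$ in $X_1$ and $\eta_n\rightharpoonup\eta$ in $X_2$, then $\mathcal J(f_n,\eta_n)\rightharpoonup\mathcal J(f,\eta)$ in $\mathcal Y$.*

**Proof.** All sequences below are bounded, so it is enough to identify the limits of weakly convergent subsequences.

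*The curves.* A weak limit of the solutions $Z_n$ of (10) lies in the ball of Proposition 1.5. The convergence is locally uniform, so the limit is symmetric and solves (10) with defect $f$. By uniqueness it is $Z$. Proposition 1.6 shows that the curves and frames converge locally with all derivatives. By (12), each ball in $\mathbb R^3$ meets only a bounded range of $s$, uniformly in $n$. The unit tubes thus converge smoothly on compact subsets of $\mathbb R^3$.

*The operators $P^\pm$.* Suppose that $Q_n\rightharpoonup Q$ in $L^2(K^\pm)$, and let $\phi_n$ solve (14) for the $n$th tube. Extend $\operatorname{grad}\phi_n$ by zero. A weak limit in $L^2(\mathbb R^3)$ vanishes outside $D_0^\pm$ and is a gradient in $D_0^\pm$. It satisfies (14) for $\psi\in C_c^\infty(\mathbb R^3)$, and by density it is the solution of (14). Hence $P_n^\pm Q_n\rightharpoonup P^\pm Q$.

*The velocities.* By dominated convergence, the Biot–Savart fields converge locally away from the curve. The fluxes $\Phi_n$ converge pointwise, owing to the first estimate in Lemma 2.2. The data $Q_n$ in Lemmas 2.3 and 2.4 therefore converge weakly, and so do the fields $\tilde u_{0,n}^\pm$.

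By Rellich's theorem, weak convergence in $H^j(K^\pm)$ or $H^{j-1/2}(\Sigma)$ implies locally uniform convergence. We may thus pass to the limit in (17), whose solution is unique, and then in the formula for $\mathcal J$. $\Box$

**Corollary 5.3** *The map $\mathcal T$ has a fixed point $f\in X_1$, and $\|f\|_{L^2}\lesssim\Lambda^{-1}$.*

**Proof.** Suppose that $f_n\rightharpoonup f$. By Lemma 5.2, every weak limit point of $\eta(f_n)$ is a solution of (18) in $X_2$, so it equals $\eta(f)$. A second application of the lemma and (19) give $\mathcal E(f_n)\rightharpoonup\mathcal E(f)$. Hence Theorem 5.1 applies, and the estimate is (20). $\Box$

**Proof of Theorem 1.2.** For the fixed point, $\mathcal J(f,\eta(f))=0$, so we have a solution of (1)–(3). The estimates follow from (12), Theorem 3.1 and Corollary 5.3. The surface is embedded by Proposition 1.6(ii), and the regularity follows from Sobolev's theorem because $j=N+2$. We still have to check the behaviour at infinity.

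As $|s|\to\infty$, the functions $Z^\varepsilon$, $\kappa$ and $\tau$ tend to zero, and so do $E\eta$ and its gradient. Thus $\Psi_\eta$ approaches a vertical translation, and $S$ approaches the unit cylinder. The fields $\tilde u^+-\nabla\theta$ and $\tilde u^--W\nabla s$ lie in $H^j(K^\pm)$. The velocity is therefore bounded and approaches (4) within distance $2$ of the curve.

At greater distances, $u^+-B$ is harmonic and square integrable. By the mean-value property it is bounded and tends to zero at infinity. The field $B$ is bounded by a constant over the distance to the curve, by (12), so it tends to zero uniformly as $x_1^2+x_2^2\to\infty$. If instead $|x_3|\to\infty$ with $x_1$, $x_2$ bounded, the vertically translated curve converges locally to the axis. Dominated convergence then shows that $B$ approaches the exterior field in (4). $\Box$

Corollary 1.3 is case (B), with the inequalities solved for $\varepsilon$.

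## Appendix A Dispersion relation

We use the recurrence relations for the Bessel functions, the monotonicity of $I_m$ and $K_m$ in the order, and the bound $I_2(x)\le\frac14xI_1(x)$. They give
$$|m|\le G_m^\pm(k)\le|m|+|k|\quad(m\ne0),\qquad\max(2,|k|)\le\frac{k^2}{G_0^-(k)}\le2+\frac{k^2}4.\tag{21}$$
The expansions of $K_0$ and $K_1$ at the origin give
$$G_1^+(k)-1=\frac{|k|K_0(|k|)}{K_1(|k|)}=k^2\big(\log(1/|k|)+O(1)\big),\qquad0<|k|\le1.\tag{22}$$

**Lemma A.1** *On the set where $\chi=0$ one has*
$$-g\gtrsim\delta^2(1+m^2+k^2)\quad\text{in case (A)},\qquad g\gtrsim\delta^2(1+|m|+|k|)\quad\text{in case (B)}.$$

**Proof.** In case (A) we have $\varrho W^2<\frac13<\beta$, and (21) yields
$$-g(0,k)\ge1-\beta-2\varrho W^2+(\beta-\tfrac14\varrho W^2)k^2,$$
$$-g(m,k)\ge(|m|-1)\big(\beta(|m|+1)-1\big)+(\beta-\varrho W^2)k^2\qquad(m\ne0).$$
The claim follows because $|k|>\delta$ when $|m|=1$.

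In case (B) we may assume that $|W|\ge2$. For $m=0$ we have $g\ge W^2\max(2,|k|)-1$. For $m\neq0$,
$$g(m,k)\ge\frac{m^2+W^2k^2}{|m|+|k|}-1.$$
If $|m|\ge2$ or $|k|\ge1$, then $|m|+|k|\le\frac34(m^2+W^2k^2)$, so that $g\gtrsim|m|+|k|$. If $|m|=1$ and $\delta<|k|<1$, then (21) and (22) give
$$g\ge k^2\big(\tfrac12W^2-\tfrac1{16}\lambda-C\big)\ge k^2.\qquad\Box$$

The positivity in case (B) is the counterpart of the stabilisation of a plasma pinch by an axial magnetic field (Kruskal & Tuck [18]).

**Remark A.2** Under (A), the proof shows that $g<0$ except at $(\pm1,0)$. Every other fixed column has a further zero. Indeed,
$$g(2,0)=1-3\beta,\qquad g(0,0)=\beta+2\varrho W^2-1.$$

- If $\beta>0$ and (A) fails, one of these numbers is nonnegative, while $g(m,k)\to-\infty$ as $|k|\to\infty$.
- If $\beta=\varrho W^2=0$, then $g(2,\cdot)$ passes from $1$ to $-1$.
- If $\beta=0<\varrho W^2$, then $g(1,k)$ is negative for small $k\ne0$ and positive for large $k$.

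In case (B) the last of these zeros lies at $|k|\approx\mathrm e^{-W^2}\le\varepsilon^2$. At such wave numbers the rotation $\Omega$ of the frame dominates the dispersion, which explains why this zero causes no resonance.
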